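# Counting $C_4$-free graphs and Sidon sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are $2^{(1/2+o(1))n^{3/2}}$ graphs on $n$ labelled vertices with no four-cycle, as conjectured by Erdős. More generally, the number of $H$-free graphs is $2^{(1+o(1))\mathrm{ex}(n,H)}$ when $H$ is $K_{2,t}$ or $K_{3,3}$. We also prove that $\{1,\dots,n\}$ has $5^{(1/2+o(1))\sqrt n}$ Sidon subsets, which determines the logarithmic asymptotics in a problem of Cameron and Erdős.

The proofs adapt the window method of Jenssen, Perkins, Potukuchi and Simkin to structures of extremal density. At this density a window cannot remove all correlations. We show that the correlations that matter form a matching constraint, and we solve the resulting extremal problem for matchings.

## 1. Introduction

How many graphs on the vertex set $[n]$ contain no four-cycle? Write $f_n(H)$ for the number of $H$-free graphs on $[n]$, and $\mathrm{ex}(n,H)$ for the largest number of edges in such a graph. The subgraphs of a single extremal graph show that $f_n(H)\ge 2^{\mathrm{ex}(n,H)}$. Erdős conjectured (see [8, 19]) that
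$$
f_n(H)=2^{(1+o(1))\mathrm{ex}(n,H)} \tag{1.1}
$$
whenever $H$ contains a cycle. Three results frame the problem.

- If $H$ is not bipartite, then (1.1) holds, by a theorem of Erdős, Frankl and Rödl [8].
- For $H=C_6$, Morris and Saxton [19] showed that (1.1) is false.
- For $H=C_4$, where $\mathrm{ex}(n,C_4)=(1/2+o(1))n^{3/2}$, Kleitman and Winston [13] proved in 1982 that $\log_2 f_n(C_4)\le(1.082+o(1))n^{3/2}$. Balogh and Wagner [4] later lowered the constant very slightly.

Balogh and Samotij [3] proved that $\log_2 f_n(K_{s,t})=O(n^{2-1/s})$. Their exponent exceeds the conjectured one by a factor greater than $2$ for both $K_{2,t}$ and $K_{3,3}$. To our knowledge, (1.1) has not been established for any bipartite graph containing a cycle.

Our main theorem says that Füredi's upper bound [11] on $\mathrm{ex}(n,K_{s,t})$ also bounds $\log_2 f_n(K_{s,t})$.

**Theorem 1.1.** *Fix $2\le s\le t$. Then*
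$$
\log_2 f_n(K_{s,t})\le\Big(\tfrac12(t-s+1)^{1/s}+o(1)\Big)n^{2-1/s}.
$$

The right-hand side is asymptotic to $\mathrm{ex}(n,K_{s,t})$ when $s=2$ [10] and when $s=t=3$ [5, 11]. In these cases the bound is sharp, and we also find the typical number of edges.

**Theorem 1.2.** *Let $H=K_{2,t}$ with $t\ge2$, or let $H=K_{3,3}$. Then (1.1) holds. In particular,*
$$
f_n(C_4)=2^{(1/2+o(1))n^{3/2}}.
$$
*Moreover, almost all $H$-free graphs on $[n]$ have $(1/2+o(1))\,\mathrm{ex}(n,H)$ edges.*

For $C_4$, the best upper bound we know of on the typical number of edges was $(1-\varepsilon)\mathrm{ex}(n,C_4)$ for a small $\varepsilon>0$ [2].

### 1.1. Sidon sets

A set of integers is a *Sidon set* if no nonzero integer is a difference of two of its elements in more than one way. The largest Sidon subset of $[n]$ has size $(1+o(1))\sqrt n$. Cameron and Erdős [6] asked how many Sidon subsets $[n]$ has. Kohayakawa, Lee, Rödl and Samotij [14] gave an upper bound of about $2^{6.44\sqrt n}$, and Saxton and Thomason [21] constructed about $2^{1.16\sqrt n}$ such sets. We show that this construction has the right exponent.

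**Theorem 1.3.** *The number of Sidon subsets of $[n]$ is $5^{(1/2+o(1))\sqrt n}$. Almost all of them have $(2/5+o(1))\sqrt n$ elements.*

### 1.2. Related work

Our starting point is the work of Jenssen, Perkins, Potukuchi and Simkin [12] on independent sets in locally tree-like hypergraphs at critical density (see also Kwan and Pham [16]). They reveal a sparse sample of a random independent set, which they call a *window*. The window costs little entropy, and what remains behaves locally like an independent sample. The idea descends from pinning lemmas such as Montanari's [18] and from the conditioning argument of Kozma and Samotij [15].

For $C_4$-free graphs, the critical density corresponds to $n^{4/3}$ edges. We work with $n^{3/2}$ edges, and the hypergraph of four-cycles among the likely edges need not be tree-like. We therefore prove a window lemma for arbitrary set families, and then describe the ways in which tree-likeness can fail.

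Several tools come from elsewhere. The window lemma plays the role of a container lemma [1, 21], and its proof uses Marton's sequential coupling [17]. Lemma 5.1 is a balanced supersaturation argument in the sense of [19]. Lemmas 5.2 and 7.2 are weighted forms of arguments of Füredi [11] and of Erdős and Turán [9]. We write the former using conditionally independent copies, as in work on Sidorenko's conjecture [23]. For regular graphs, the sharp bound on the number of matchings is due to Davies, Jenssen, Perkins and Roberts [7]. We need a bound for irregular graphs, and prove it by induction at a vertex of maximum degree, as was done for independent sets in [20].

### 1.3. Organization

Section 2 collects elementary facts. Section 3 outlines the argument and deduces Theorems 1.1 and 1.2 from two statements. Section 4 proves the window lemma, and Sections 5 and 6 prove the two statements. Section 7 proves Theorem 1.3.

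## 2. Preliminaries

Logarithms are natural unless a base is shown, $n$ is large, and $L=\log n$. A quantity is *polylogarithmic* if it is at most a fixed power of $L$. We identify graphs with their edge sets.

### 2.1. Entropy

We write $\mathbb H$ for Shannon entropy and $h(x)=-x\log x-(1-x)\log(1-x)$. Subadditivity and concavity give the following bound.

**Observation 2.1.** *If $S$ is a random subset of $V$ and $\mathbb E|S|\le\mu\le|V|$, then*
$$
\mathbb H(S)\le\sum_{v\in V}h(\mathbb P(v\in S))\le\mu\log(e|V|/\mu).
$$

In each application we count subsets of size at most $m$ of a set $V$, where $\sqrt n\le m\le|V|\le n^2$. Call a random subset of $V$ *negligible* if its expected size and its entropy are both $o(m)$. A union of boundedly many negligible sets is negligible. By Observation 2.1, so is any random set of expected size $O(m/L^2)$.

### 2.2. Graphs

For a graph $T$, let $T[w]$ denote the closed neighbourhood of $w$. The Caro–Wei inequality says that every finite vertex set $N$ contains a $T$-independent set of size at least
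$$
\sum_{w\in N}\frac1{|T[w]\cap N|}. \tag{2.1}
$$

Fix $2\le s\le t$, and put $d=n^{1-1/s}$ and $\gamma=1/s^2$. We often use the identity $nd^s=n^s$.

**Observation 2.2.** *Let $G$ be a $K_{s,t}$-free graph on $[n]$.*

*(a) Every vertex set $U$ meets $O(n|U|^{1-1/s})$ edges of $G$. In particular, $|G|=O(nd)$.*

*(b) If $T$ is any graph on $[n]$ of maximum degree at most $D$, then $G$ has $O(Dn^{1-\gamma}d)$ paths $wuw'$ with $ww'\in T$.*

*Proof.* We have $\sum_v\binom{\deg v}{s}\le(t-1)\binom ns$, so $\sum_v(\deg v)^s=O(n^s)$. Hölder's inequality gives (a).

For (b), at most $Dn^{1-\gamma}d$ of the paths have $\deg u\le dn^{-\gamma}$. Fix $ww'\in T$, and suppose that $w,w'$ have $N$ common neighbours of larger degree. Together with any $s-2$ further vertices, $w$ and $w'$ have at most $t-1$ common neighbours. Hence
$$
N\binom{\lceil dn^{-\gamma}\rceil-2}{s-2}\le(t-1)\binom n{s-2},
$$
so $N=O(n^{(s-2)(1/s+\gamma)})=O(dn^{-\gamma})$. Now sum over the at most $Dn$ edges of $T$. ∎

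## 3. Overview of the proof

The blow-up construction of Morris and Saxton [19] shows what a proof must contend with. Take an extremal $C_4$-free graph on $n/k$ vertices. Replace each vertex by $k$ copies, and each edge by an arbitrary matching between the two sets of copies. The result is $C_4$-free. Since $K_{2,2}$ has seven matchings, the choice $k=2$ produces
$$
7^{(1/2+o(1))(n/2)^{3/2}}=2^{(0.4962\ldots+o(1))n^{3/2}}
$$
graphs. So the exponent $1/2$ beats this competitor by less than one percent.

We show that every large family resembles such a construction. The window lemma supplies a graph of likely edges in which copies of $K_{s,t}$ cannot be well spread. This forces most of the relevant copies to contain *twins*, two vertices with an unusually large common neighbourhood. Each vertex has few twins, so a vertex of a $K_{s,t}$-free graph is rarely joined to two twins. We then split each vertex into *ports*, one for each group of twins among its likely neighbours. Apart from a negligible set of edges, our graph becomes a matching between ports.

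**Proposition 3.1.** *Let $\mathcal F$ be a nonempty family of $K_{s,t}$-free graphs on $[n]$. There are a random $G\in\mathcal F$, a fixed graph $F$, and a random matching $M$ of $F$ such that, uniformly in $\mathcal F$,*

*(i) $\log|\mathcal F|\le\mathbb H(M)+o(nd)$;*

*(ii) $\mathbb E|G|=\mathbb E|M|+o(nd)$;*

*(iii) $\sum_{v\in V(F)}\sqrt{\deg_F v}\le\big((t-s+1)^{1/s}+o(1)\big)nd$.*

Let $Z(F)$ be the number of matchings of $F$, including the empty one. The next lemma says that isolated edges make the best use of the budget in (iii).

**Lemma 3.2.** *Every graph $F$ satisfies*
$$
\log_2Z(F)\le\frac12\sum_v\sqrt{\deg v}-\frac1{1000}\sum_{v:\,\deg v\ge2}\sqrt{\deg v}.
$$

We first deduce the main theorems from these two statements.

*Proof of Theorems 1.1 and 1.2.* Apply Proposition 3.1 to the family of all $K_{s,t}$-free graphs. Since $\mathbb H(M)\le\log Z(F)$, Lemma 3.2 gives Theorem 1.1. This implies (1.1) for the graphs $H$ in Theorem 1.2.

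For the last assertion, write $\mathrm{ex}=\mathrm{ex}(n,H)$ and fix $\varepsilon>0$. Let $\mathcal F$ be either the family of $H$-free graphs with at least $(1/2+\varepsilon)\mathrm{ex}$ edges, or the family of those with at most $(1/2-\varepsilon)\mathrm{ex}$ edges. Suppose that $\log_2|\mathcal F|\ge(1-o(1))\mathrm{ex}$ along a subsequence.

Proposition 3.1 and Lemma 3.2 give $\sum_{\deg v\ge2}\sqrt{\deg v}=o(\mathrm{ex})$. Hence $o(\mathrm{ex})$ edges of $M$ meet a vertex of degree at least $2$, and the set of these edges has entropy at most $\sum_{\deg v\ge2}\log(1+\deg v)=o(\mathrm{ex})$.

Let $F$ have $N$ isolated edges, of which $M$ contains $\alpha N$ in expectation. By (iii), $N\le(1+o(1))\mathrm{ex}$. By (i), $Nh(\alpha)\ge(\log 2-o(1))\mathrm{ex}$. Thus $N=(1+o(1))\mathrm{ex}$ and $\alpha\to1/2$. By (ii), $\mathbb E|G|=(1/2+o(1))\mathrm{ex}$, contrary to the choice of $\mathcal F$. ∎

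## 4. The window

Let $\mathcal F$ be a nonempty family of subsets of $V$, each of size at most $m$, where $\sqrt n\le m\le|V|\le n^2$. A tuple in $V^k$ is *forbidden* if no member of $\mathcal F$ contains all its entries.

**Lemma 4.1 (Window lemma).** *There is a random $S\in\mathcal F$ with $\mathbb H(S)\ge\log|\mathcal F|-O(m/L)$ whose marginals $x_v=\mathbb P(v\in S)$ have the following property. Let $k\ge2$, $A\ge0$, $B=(k-1)(2A+4)$ and $n\ge n_0(k,A)$. Then no random forbidden tuple $(\xi_1,\dots,\xi_k)$ satisfies*
$$
\mathbb P(\xi_j=v_j\text{ for all }j\in J)\le\frac{\theta_J}{m}\prod_{j\in J}x_{v_j},
\qquad
\theta_J=\begin{cases}L^A&|J|=1,\\ L^{-B}&|J|\ge2,\end{cases} \tag{4.1}
$$
*for all nonempty $J\subseteq[k]$ and all $(v_j)\in V^J$.*

*Proof.* Among all distributions on $\mathcal F$, choose one that maximizes
$$
\mathbb H(S)-L^{-2}\sum_vh(x_v).
$$
By Observation 2.1, the sum is $O(mL)$ for every distribution. Comparison with the uniform distribution gives the stated bound on $\mathbb H(S)$.

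Let $W$ be any finite-valued random variable defined jointly with $S$. Each conditional law of $S$ given $W$ competes in the maximization. Averaging over $W$ gives, in terms of mutual information,
$$
\sum_vI(\mathbf 1_{v\in S};W)\le L^2I(S;W)\le L^2\,\mathbb H(W).
$$
The relative entropy between Bernoulli laws with means $a$ and $b$ is at least $(a-b)^2/(2(a+b))$. Since $\sum_vx_v\le m$, the Cauchy–Schwarz inequality gives
$$
\mathbb E\sum_v\big|\mathbb P(v\in S\mid W)-x_v\big|\le2L\sqrt{m\,\mathbb H(W)}. \tag{4.2}
$$

We now reveal a window. Put $r=\lceil mL^{-2A-4}\rceil$. Given $S$, draw independent samples $\sigma_1,\dots,\sigma_{kr}$. Each equals any given element of $S$ with probability $1/m$, and otherwise equals a dummy symbol. The unconditional law $\nu$ of a sample has $\nu(v)=x_v/m$.

Apply (4.2) to $W=(\sigma_1,\dots,\sigma_{i-1})$, whose entropy is $O(rL)$. The expected total variation distance between $\nu$ and the law of $\sigma_i$ given $W$ is then at most $\varepsilon$, where $\varepsilon=O(L^{-A-1/2})$. Couple these two laws optimally for $i=1,2,\dots$ in turn. We obtain *independent* variables $y_1,\dots,y_{kr}$, each of law $\nu$, with
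$$
\mathbb P(y_i\ne\sigma_i)\le\varepsilon\qquad\text{for every }i.
$$

Suppose that a random forbidden tuple satisfies (4.1), and let $g$ be the density of its law with respect to $\nu^{\otimes k}$. Divide $[kr]$ into sets $I_1,\dots,I_k$ of size $r$, and put
$$
\Phi=r^{-k}\sum_{i_1\in I_1,\dots,i_k\in I_k}g(y_{i_1},\dots,y_{i_k}).
$$
Then $\mathbb E\Phi=1$. Let $\Phi_i$ be the contribution of the terms that use the index $i$. Since $S$ contains no forbidden tuple,
$$
\Phi\le\sum_i\mathbf 1_{y_i\ne\sigma_i}\Phi_i. \tag{4.3}
$$

Fix $i\in I_j$ and expand $\Phi_i^2$. For each $J\ni j$, at most $r^{2k-|J|-1}$ pairs of index vectors agree in exactly the positions of $J$. For such a pair, the expected product of the two values of $g$ is $\int g_J^2\,d\nu^{\otimes J}$, where $g_J$ is the density of $(\xi_l)_{l\in J}$. This is at most $\max g_J\le\theta_Jm^{|J|-1}$. Therefore
$$
\mathbb E\Phi_i^2\le r^{-2}\sum_{J\ni j}\theta_J(m/r)^{|J|-1}=O(L^Ar^{-2}).
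$$
By (4.3) and Cauchy–Schwarz, $1=\mathbb E\Phi=O(\sqrt{\varepsilon L^A})=o(1)$, a contradiction. ∎

When the marginals are not too small, only pairs of entries need to be checked.

**Corollary 4.2.** *For all $k,A,A_0$ there is $B$ such that the following holds for large $n$. No random forbidden $k$-tuple with entries in $\{v:x_v\ge L^{-A_0}\}$ satisfies*
$$
\mathbb P(\xi_i=v)\le L^A/m,\qquad\mathbb P(\xi_i=v,\ \xi_j=v')\le L^{-B}/m
$$
*for all $i\ne j$ and all $v,v'$.*

*Proof.* Apply Lemma 4.1 with $A+A_0$ in place of $A$, and increase the resulting $B$ by $kA_0$. ∎

## 5. From $K_{s,t}$-free graphs to matchings

In this section we prove Proposition 3.1. Let $V=\binom{[n]}2$, and let $m=\Theta(nd)$ bound the number of edges in a $K_{s,t}$-free graph. Let $G\in\mathcal F$ be the random graph given by Lemma 4.1, with marginals $x_e$. The $st$ edges of a labelled copy of $K_{s,t}$ form a forbidden tuple.

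We need two lemmas. The first disposes of very small marginals.

**Lemma 5.1.** *There is a constant $A_0=A_0(s,t)$ such that the following holds with $p_0=L^{-A_0}$ and $K=L^4/p_0$. Some graph $X$ on $[n]$ has maximum degree at most $Kd$, has $x_e\ge p_0$ for all $e\in X$, and leaves $G\setminus X$ negligible.*

The second is a weighted version of Füredi's bound.

**Lemma 5.2.** *There is a graph $T$ on $[n]$ of polylogarithmic maximum degree such that, uniformly over $Y\subseteq X$,*
$$
\sum_{(u,w):\,uw\in Y}a_Y(u,w)^{-1/s}\le\big((t-s+1)^{1/s}+o(1)\big)nd, \tag{5.1}
$$
*where the sum is over ordered pairs and $a_Y(u,w)=|T[w]\cap N_Y(u)|$.*

Since $a_Y\ge1$, the bound (5.1) also holds with the exponent $-1/2$ on the left.

*Proof of Proposition 3.1.* Put $R=\lceil\sqrt L\rceil$. Call two distinct vertices *close* if their distance in $T$ is at most $2R$. Each vertex is close to $L^{O(R)}=n^{o(1)}$ others. Call a path $wuw'$ in $G$ *bad* if $w$ and $w'$ are close. By Observation 2.2(b), there are always $O(mn^{-\gamma/2})$ bad paths.

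*Intermediate marginals.* For $p_0\le p\le1$, let $X_p=\{e\in X:x_e\ge p\}$. We claim that
$$
|X_p|=O(m/\sqrt p). \tag{5.2}
$$
Write $Y=X_p$, and assume that $|Y|\ge m$. Summing over the $2|Y|$ ordered pairs in (5.1),
$$
p\sum a_Y(u,w)\le\mathbb E\sum|T[w]\cap N_G(u)|\le2|Y|+\mathbb E\sum\binom{|T[w]\cap N_G(u)|}2\le4|Y|.
$$
The last step holds because the final sum counts only bad paths, each polylogarithmically many times. Thus $a_Y$ has average at most $2/p$. By convexity, $\sum a_Y^{-1/2}\ge2|Y|\sqrt{p/2}$, and (5.2) follows from (5.1).

From now on let $Y=X_{1/R}$. By (5.2), the edges of $G\cap X$ with $p\le x_e<2p$ contribute $O(m\sqrt p\log(1/p))$ to the entropy and to the expected size. Summing over $p=2^ip_0<1/R$ and using Lemma 5.1, we see that $G\setminus Y$ is negligible. Also, $|Y|=O(m\sqrt R)$.

*Ports.* A *port at $u$* is a connected component of the subgraph of $T$ induced on $N_Y(u)$. Ports at different vertices are regarded as distinct. Let $F$ be the graph whose vertices are the ports, in which each $uw\in Y$ joins the port at $u$ containing $w$ to the port at $w$ containing $u$.

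A port $P$ has degree $|P|$ in $F$, and the port at $u$ containing $w$ has size at least $a_Y(u,w)$. Therefore
$$
\sum_P\sqrt{|P|}\le\sum_{(u,w):\,uw\in Y}a_Y(u,w)^{-1/2},
$$
which gives (iii).

*The matching.* Delete from $G\cap Y$ all edges that lie in bad paths. They form a negligible set. A port of size at most $R$ now meets at most one remaining edge.

Consider a larger port $P$ at $u$. For the remaining edges $uw$ with $w\in P$, the balls of radius $R$ about the vertices $w$ within $P$ are disjoint. Each has at least $R$ vertices, because $P$ is connected. So $P$ meets at most $|P|/R$ remaining edges.

In total, at most $2|Y|/R$ remaining edges meet a port of size greater than $R$. They form a subset of $Y$, so by Observation 2.1 their entropy is $O(|Y|\log R/R)=o(m)$. Delete them too. What is left is a matching $M$ of $F$, and $G\setminus M$ is negligible. This gives (ii). Together with $\log|\mathcal F|\le\mathbb H(G)+o(m)$, it gives (i). ∎

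It remains to prove the two lemmas. Below, fixing an edge of a labelled $K_{s,t}$ fixes its two labelled ends up to a twofold choice, which we absorb into the $O(\cdot)$ notation.

### 5.1. Very small marginals

*Proof of Lemma 5.1.* Call a vertex a *hub* if its expected degree in $G$ exceeds $L^4d$. There are $O(n/L^4)$ hubs. By Observation 2.2(a), they meet $O(m/L^2)$ edges of $G$. Let $X$ consist of the pairs $e$ that contain no hub and have $x_e\ge p_0$. Its maximum degree is at most $Kd$.

For $p\le p_0$, let $Y$ consist of the pairs that contain no hub and have $p\le x_e<2p$. We will show that
$$
p|Y|\le nd/L^3. \tag{5.3}
$$
This suffices. Indeed, $O(L)$ such levels cover all marginals between $n^{-2}$ and $p_0$, and smaller marginals sum to at most $1$. Hence $\mathbb E|G\setminus X|=O(m/L^2)$.

Suppose that (5.3) fails, and put $\rho=(pL^3)^{-s}$. We will have $A_0\ge4$, so $\rho\to\infty$. The average degree of $Y$ is at least $2d/(pL^3)$. By convexity, $Y$ contains at least $2n^s\rho$ labelled stars with centre $z_1$ and distinct leaves $u_1,\dots,u_s$. Call a star *rich* if its leaves have at least $\rho$ common neighbours. At least $n^s\rho$ stars are rich.

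Choose a rich star uniformly. Then choose $z_2,\dots,z_t$ uniformly without replacement among the other common neighbours of its leaves. This is a random labelled $K_{s,t}$, and its law is symmetric in $z_1,\dots,z_t$. The probability that all the $u$'s and $j\ge1$ of the $z$'s take specified values is $O(n^{-s}\rho^{-j})$.

Let $J$ be a nonempty set of edges of $K_{s,t}$ that meets $i$ of the $u$'s and $j$ of the $z$'s. Then $|J|\le ij$. Since $Y$ has maximum degree at most $L^4d/p$, the edges of $J$ take specified values with probability
$$
O\big((L^4d/p)^{s-i}n^{-s}\rho^{-j}\big)
\le L^A\,d^{1-i}\,p^{(s-i)(j-1)}\cdot\frac{p^{|J|}}m,
$$
where $A=4s+3st+1$. If $i\ge2$, then $d^{1-i}\le n^{-1/2}$. If $i=1$ and $j\ge2$, then $p^{(s-i)(j-1)}\le p_0$. Take $B=(st-1)(2A+4)$ and $A_0=A+B$. Then (4.1) holds, contradicting Lemma 4.1. ∎

### 5.2. Twins

**Lemma 5.3.** *For every constant $C$ there is a graph $T$ on $[n]$, of polylogarithmic maximum degree, with the following property. At most $n^s/L^C$ tuples of $s$ distinct vertices have a $T$-independent set of size $t$ in their common $X$-neighbourhood.*

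We call these tuples *exceptional*.

*Proof.* Let $\theta=L^{-A_1}$, where $A_1$ will be large. Join two distinct vertices in $T$, and call them *twins*, if they have at least $\theta d$ common neighbours in $X$.

Suppose that some $w$ has a set $U$ of $D=\lceil sK/(p_0\theta)\rceil$ twins. Then
$$
\mathbb E\sum_{u\in N_X(w)}|N_G(u)\cap U|\ge Dp_0\theta d\ge sKd.
$$
However, $k\le s-1+\binom ks$ for all integers $k\ge0$, and $G$ is $K_{s,t}$-free. So the sum is always at most $(s-1)Kd+(t-1)\binom Ds<sKd$. Hence $T$ has maximum degree less than $D$.

Now suppose that more than $n^s/L^C$ tuples are exceptional. For each of them, fix $t$ common neighbours $z_1,\dots,z_t$, no two of which are twins. A uniformly random exceptional tuple $(u_1,\dots,u_s)$ then gives a random $K_{s,t}$ in $X$.

Fixing one edge $u_iz_j$ leaves $O((Kd)^{s-1})$ tuples, so it has probability $O(L^CK^{s-1}/m)$. Fixing two edges at different $u$'s leaves $O((Kd)^{s-2})$ tuples. Fixing two edges $u_iz_j$ and $u_iz_{j'}$ leaves $O((\theta d)^{s-1})$ tuples, because $z_j$ and $z_{j'}$ are not twins. So any two edges take specified values with probability $O(L^C\theta/m)$. For large enough $A_1$, this contradicts Corollary 4.2. ∎

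### 5.3. The weighted Füredi bound

*Proof of Lemma 5.2.* Take $T$ from Lemma 5.3, for a constant $C=C(s,t)$ chosen below. Write $a=a_Y$, and let $\Omega$ be the left side of (5.1). We may assume that $\Omega\ge nd$.

Choose an ordered edge $(u,w)$ of $Y$ with probability $a(u,w)^{-1/s}/\Omega$, which is at most $1/(nd)$. Given $u$, let $\mathbf w=(w_1,\dots,w_{s-1})$ consist of conditionally independent copies of $w$. Given $\mathbf w$, let $\mathbf u=(u_1,\dots,u_s)$ consist of conditionally independent copies of $u$. Each pair $(u_i,w_j)$ has the law of $(u,w)$. We write $\pi$ for the marginal and conditional probability mass functions of these variables.

*Step 1: typical outcomes.* Call $(\mathbf u,\mathbf w)$ *typical* if the $u_i$ are distinct and
$$
\pi(u_i)\ge\frac1{L^2n}\ \text{ for all }i,\qquad\pi(\mathbf w)\ge\frac1{L^2n^{s-1}}. \tag{5.4}
$$
The inequalities (5.4) fail with probability $O(L^{-2})$. When they hold, we have $\pi(w_j\mid u_i)\le L^2/d$, and hence $\pi(u_i,\mathbf w)\le L^{2s-4}/(nd^{s-1})$. It follows that
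$$
\pi(u_i\mid\mathbf w)\le L^{2s-2}n^{-1/s},\qquad\pi(\mathbf u,\mathbf w)\le L^{2s^2}n^{-s}. \tag{5.5}
$$
The first bound makes coincidences among the $u_i$ unlikely, so the outcome is typical with probability $1-O(L^{-2})$.

*Step 2: the tuple $\mathbf u$ is rarely exceptional.* Let $\beta=L^{-A_2}$, and let $\mathcal E$ be the event that the outcome is typical and $\pi(w_1\mid\mathbf u)<\beta$. We claim that $\mathbb P(\mathcal E)\le L^{-2}$ if $A_2=A_2(s,t)$ is large enough.

Suppose not. Given $\mathbf u$, take $t$ conditionally independent copies of $\mathbf w$, with first coordinates $z_1,\dots,z_t$. By Jensen's inequality, all the copies satisfy $\mathcal E$ with probability at least $L^{-2t}$. The probability that they do so and that two of the $z_j$ coincide is at most $t^2\beta$. Condition on all copies satisfying $\mathcal E$ with the $z_j$ distinct. If $A_2>2t$, this event has probability at least $L^{-2t}/2$, and we obtain a random $K_{s,t}$ in $X$.

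In this copy, one edge takes a specified value with probability $O(L^{2t}/m)$. Two edges at different $z$'s take specified values with probability $O(L^{2t}\beta/m)$, by the definition of $\mathcal E$. For two edges at the same $z$, the probability is $O(L^{2t+2s}n^{-1/s}/m)$, by (5.5). For large $A_2$ this contradicts Corollary 4.2, and the claim follows.

By symmetry, with probability $1-O(L^{-2})$ the outcome is typical and $\pi(w_j\mid\mathbf u)\ge\beta$ for all $j$. For each $\mathbf u$, at most $\beta^{1-s}$ vectors $\mathbf w$ have the latter property. By (5.5),
$$
\mathbb P(\mathbf u\text{ is exceptional})\le O(L^{-2})+\frac{n^s}{L^C}\cdot\beta^{1-s}\cdot\frac{L^{2s^2}}{n^s}=O(L^{-2}),
$$
where we choose $C=(s-1)A_2+2s^2+2$.

*Step 3: an upper bound on entropy.* Let $\mathbf w^-=(w_1,\dots,w_{s-2})$, which is empty if $s=2$. Let $\mathcal G$ be the event that $\mathbf u$ has distinct entries and is not exceptional, and that the $w_j$ are distinct and $T$-independent. Recall that $\pi(w_j\mid u_1)\le L^2/d$ whenever $\pi(u_1)\ge1/(L^2n)$. Since $T$ has polylogarithmic degrees, Steps 1 and 2 give $\mathbb P(\mathcal G)=1-O(L^{-2})$.

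Let $N$ be the set of common $Y$-neighbours of $u_1,\dots,u_s$ outside $\bigcup_{j\le s-2}T[w_j]$. On $\mathcal G$ we have $w_{s-1}\in N$. Moreover, a $T$-independent subset of $N$ has size at most $t-s+1$, since it stays independent when $w_1,\dots,w_{s-2}$ are added. By (2.1),
$$
\sum_{z\in N}\frac1{a(u_1,z)}\le\sum_{z\in N}\frac1{|T[z]\cap N|}\le t-s+1.
$$
Apply Gibbs' inequality with these weights on $\mathcal G$, and use the trivial entropy bound $L$ off $\mathcal G$. Since $\mathbb H(\mathbf 1_{\mathcal G})=o(1)$, we obtain
$$
\mathbb H(w_{s-1}\mid\mathbf u,\mathbf w^-)\le\log(t-s+1)+\mathbb E\log a(u,w)+o(1). \tag{5.6}
$$

*Step 4: a lower bound on entropy.* Conditional independence and subadditivity give, respectively,
$$
\mathbb H(\mathbf u,\mathbf w)=s\,\mathbb H(u,\mathbf w)-(s-1)\mathbb H(\mathbf w),
$$
$$
\mathbb H(\mathbf u,\mathbf w^-)\le s\,\mathbb H(u,\mathbf w^-)-(s-1)\mathbb H(\mathbf w^-).
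$$
Subtracting, we find that
$$
\mathbb H(w_{s-1}\mid\mathbf u,\mathbf w^-)\ge s\,\mathbb H(w\mid u)-(s-1)L\ge s\,\mathbb H(u,w)-(2s-1)L.
$$
Finally, $s\,\mathbb H(u,w)=s\log\Omega+\mathbb E\log a(u,w)$. Comparison with (5.6) yields
$$
s\log\Omega\le(2s-1)\log n+\log(t-s+1)+o(1),
$$
which is (5.1). ∎

## 6. Counting matchings

*Proof of Lemma 3.2.* Put $c_0=1$, $c_1=\sqrt2$, and $c_k=2^{0.499\sqrt k}$ for $k\ge2$. We must show that
$$
Z(F)\le B(F):=\prod_vc_{\deg v}.
$$
Let $r_k=c_{k-1}/c_k$. To four decimal places, the values we need are as follows.

| $k$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| $c_k$ | 1.4142 | 1.6309 | 1.8204 | 1.9972 | 2.1671 | 2.3332 |
| $r_k$ | 0.7071 | 0.8671 | 0.8959 | 0.9115 | 0.9216 | 0.9288 |

The sequence $(r_k)$ is increasing and bounded by $1$. We use induction on the number of edges. Both $Z$ and $B$ are multiplicative over components, so we may assume that $F$ is connected with maximum degree $\Delta\ge1$.

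If $F$ is a star, then $Z(F)=\Delta+1\le c_\Delta2^{\Delta/2}$. Let $\varphi$ be the golden ratio, so that $\varphi<c_2$. A path on $k\ge2$ vertices has at most $2\varphi^{k-2}$ matchings, by the Fibonacci recurrence. A cycle of length $k$ has $\varphi^k+(-\varphi)^{-k}\le7^{k/4}<c_2^k$ matchings. So we may assume that $\Delta\ge3$ and that $F$ is not a star.

Choose an edge $uv$ with $\deg v=\Delta$ and with $k=\deg u$ as large as possible. Then $k\ge2$. We have $Z(F)=Z(F-uv)+Z(F-u-v)$. Lowering a degree from $j$ to $j-1$ multiplies $B$ by $r_j$. The neighbours of $v$ have degree at most $k$, and those of $u$ have degree at most $\Delta$. By induction,
$$
\frac{Z(F)}{B(F)}\le r_\Delta r_k+\frac{r_k^{\Delta-1}r_\Delta^{k-1}}{c_\Delta c_k}. \tag{6.1}
$$

*Case 1: $k\ge3$.* Since $r_k\le r_\Delta$, the numerator in (6.1) is at most $r_k^{k-1}r_\Delta^{\Delta-1}$. For $j\ge3$, put $\tau_j=\sqrt j-\sqrt{j-1}$. Then $r_j=2^{-0.499\tau_j}$ and
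$$
\sqrt j+(j-1)\tau_j=\frac3{4\tau_j}+\frac{\tau_j^3}4\ge\frac3{4\tau_j}.
$$
Let $\tau=(\tau_k+\tau_\Delta)/2\le0.318$. By convexity of $1/\tau$, the right side of (6.1) is at most
$$
2^{-0.998\tau}+2^{-0.7485/\tau}.
$$
At $\tau=0.318$ this is less than $0.999$. On $(0,0.318]$, the function $(1-2^{-0.998\tau})/\tau$ is decreasing and $2^{-0.7485/\tau}/\tau$ is increasing. So the sum is less than $1$ on the whole interval.

*Case 2: $k=2$ and $\Delta\ge4$.* If $\Delta\in\{4,5\}$, the right side of (6.1) is at most $r_5\big(r_2+r_2^3/(c_2c_4)\big)<0.99$. If $\Delta\ge6$, it is at most $r_2+r_2^5/(c_2c_6)<0.997$.

*Case 3: $k=2$ and $\Delta=3$.* By the choice of $uv$, no two vertices of degree $3$ are adjacent. Let $v'$ be the other neighbour of $u$. If $\deg v'\le2$, then (6.1) improves to
$$
\frac{Z(F)}{B(F)}\le r_2r_3+\frac{r_2^3}{c_2c_3}<0.998.
$$
If $\deg v'=3$, we instead use $Z(F)=Z(F-u)+Z(F-u-v)+Z(F-u-v')$. This gives
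$$
\frac{Z(F)}{B(F)}\le\frac{r_3^2}{c_2}+\frac{2r_3r_2^2}{c_2c_3}<0.95.
$$
In every case $Z(F)\le B(F)$. ∎

This completes the proofs of Theorems 1.1 and 1.2.

## 7. Sidon sets

Let $\mathcal F$ be any nonempty family of Sidon subsets of $[n]$. Its members have size at most $m=\lceil2\sqrt n\rceil$. Let $S\in\mathcal F$ and $(x_a)_{a\in[n]}$ be given by Lemma 4.1.

By a *pair* we mean two integers $a<b$, and its *gap* is $b-a$. Two distinct pairs $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$ with the same gap form a forbidden quadruple. We follow the plan of Section 5.

### 7.1. Very small marginals

**Lemma 7.1.** *There is an absolute constant $A_0$ such that, with $p_0=L^{-A_0}$ and $X_0=\{a:x_a\ge p_0\}$, the set $S\setminus X_0$ is negligible.*

*Proof.* As in Lemma 5.1, it suffices to show that $Y=\{a:p\le x_a<2p\}$ satisfies $p|Y|\le\sqrt n/L^3$ for all $p\le p_0$.

Suppose not, and put $\rho=1/(5p^2L^6)$. Then $Y$ contains at least $2n\rho$ pairs. At least $n\rho$ of them have a gap that occurs at least $\rho$ times in $Y$. Choose such a pair $(\xi_1,\xi_2)$ uniformly. Then choose $(\xi_3,\xi_4)$ uniformly among the other pairs in $Y$ with the same gap.

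Each of the two pairs takes a given value with probability at most $1/(n\rho)$. The quadruple does so with probability at most $2/(n\rho^2)$, and any three entries determine the fourth. Since $|Y|\le m/p$, the probability in (4.1) is

- $O(L^6p/m)$ if $|J|=1$;
- $O(L^6p^2/n)$ if $J=\{1,2\}$ or $J=\{3,4\}$;
- $O(L^{12}p^3/m)$ for the other sets $J$ of size $2$;
- $O(L^{12}p^4/n)$ if $|J|\ge3$.

Take $A=7$, $B=3(2A+4)$ and $A_0=B+13$. Then (4.1) holds, contradicting Lemma 4.1. ∎

### 7.2. Popular isometries

Twins now arise from isometries of $\mathbb Z$, that is, from maps $z\mapsto\pm z+b$.

**Lemma 7.2.** *There are a set $X\subseteq X_0$ with $S\setminus X$ negligible, and a set $\Gamma$ of polylogarithmically many isometries, with the following properties. The set $\Gamma$ contains the identity and is closed under inverses. If $T$ is the graph on $\mathbb Z$ given by $T[a]=\{\psi(a):\psi\in\Gamma\}$, then uniformly over $Y\subseteq X$,*
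$$
\sum_{a\in Y}|T[a]\cap Y|^{-1/2}\le(1+o(1))\sqrt n. \tag{7.1}
$$

*Proof.* Note that $|X_0|\le m/p_0$. Let $\theta=L^{-A_1}$, where $A_1$ will be large. Let $\Gamma$ consist of the identity and all isometries $\psi$ with $|X_0\cap\psi(X_0)|\ge\theta\sqrt n$. This set is closed under inverses.

Suppose that $\Gamma$ contains $D=\lceil3/(p_0^2\theta)\rceil$ nonzero translations, or $D$ reflections. The corresponding sets $X_0\cap\psi(S)$ each have expected size at least $p_0\theta\sqrt n$. Any two of them share at most one point, since they lie in distinct translates of a Sidon set. Hence $Dp_0\theta\sqrt n\le|X_0|+\binom D2$, which is false. So $|\Gamma|\le2D$.

Two distinct isometries agree at no more than one point. Form $X$ by deleting from $X_0$ the at most $|\Gamma|^2$ points where two members of $\Gamma$ agree. Then $S\setminus X$ is negligible.

Call two pairs in $X$ *related* if a member of $\Gamma$ maps one onto the other as a set. For each gap $g$, repeatedly remove two unrelated pairs with gap $g$, until the remaining pairs with that gap are mutually related. Suppose that this takes $q_g$ steps. Each step gives a forbidden quadruple. We claim that
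$$
Q:=\sum_gq_g\le n/L^2. \tag{7.2}
$$

Otherwise, choose one of these $Q$ quadruples uniformly. Either of its two pairs determines it, so fixing one entry leaves at most $|X|$ possibilities. Fixing one entry from each pair determines an isometry $\psi$ that takes the first pair to the second. This is a translation if the two entries are both the smaller or both the larger in their pairs, and a reflection otherwise. The other entries have the form $z,\psi(z)\in X$. Since $\psi\notin\Gamma$, there are fewer than $\theta\sqrt n$ possibilities.

Thus one entry takes a specified value with probability $O(L^{A_0+2}/m)$, and two entries do so with probability $O(L^2\theta/m)$. For large $A_1$ this contradicts Corollary 4.2, proving (7.2).

Now let $Y\subseteq X$. Put $\omega(a)=|T[a]\cap Y|^{-1/2}$ for $a\in Y$, and $\omega(a)=0$ otherwise. Suppose that $j$ of the remaining pairs with gap $g$ lie in $Y$. Each of them is mapped into $Y$ by at least $j$ members of $\Gamma$, and these members take distinct values at every point of $X$. So both of its elements have weight at most $j^{-1/2}$. It follows that
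$$
\sum_a\omega(a)\omega(a+g)\le1+2q_g\qquad(g\ge1).
$$
Let $\ell=\lfloor n/L\rfloor$. By Cauchy–Schwarz and (7.2),
$$
\frac{\ell^2}{n+\ell}\Big(\sum_a\omega(a)\Big)^2
\le\sum_{z\in\mathbb Z}\Big(\sum_{i=1}^\ell\omega(z-i)\Big)^2
\le\ell|Y|+\ell^2+4\ell Q=(1+o(1))\ell^2.
$$
This proves (7.1). ∎

### 7.3. Proof of Theorem 1.3

*The upper bound.* Put $R=\lceil\sqrt L\rceil$, and call a pair in $S$ *bad* if its elements are within distance $2R$ in $T$. One element of a bad pair is the image of the other under a product of $2R$ members of $\Gamma$. Since $S$ is a Sidon set, each isometry accounts for at most one pair. So there are at most $|\Gamma|^{2R}=n^{o(1)}$ bad pairs.

For $p_0\le p\le1$, let $X_p=\{a\in X:x_a\ge p\}$. Then
$$
p\sum_{a\in X_p}|T[a]\cap X_p|\le\mathbb E\sum_{a\in X_p}|T[a]\cap S|\le|X_p|+n^{o(1)}.
$$
As in (5.2), convexity and (7.1) give $|X_p|=O(m/\sqrt p)$. Set $Y=X_{1/R}$. Summing over dyadic ranges of marginals shows that $S\setminus Y$ is negligible, and we have $|Y|=O(m\sqrt R)$.

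Let $P$ range over the components of the subgraph of $T$ induced on $Y$. By (7.1),
$$
\sum_P\sqrt{|P|}\le(1+o(1))\sqrt n. \tag{7.3}
$$

Delete from $S\cap Y$ the elements of bad pairs. A component of size at most $R$ then contains at most one remaining element. A larger component $P$ contains at most $|P|/R$, since the balls of radius $R$ about these elements are disjoint. By Observation 2.1, the remaining elements in large components form a negligible set, and we delete them too. We are left with a set $M$ that meets each component at most once, and $S\setminus M$ is negligible. Hence
$$
\log|\mathcal F|\le\mathbb H(M)+o(\sqrt n)\le\sum_P\log(1+|P|)+o(\sqrt n). \tag{7.4}
$$

Over positive integers, $\log(1+k)/\sqrt k$ increases up to $k=4$ and decreases afterwards. Its values at $k=3,4,5$ are $0.8003\ldots$, $0.8047\ldots$ and $0.8012\ldots$. Its maximum is therefore $\frac12\log5$, and (7.3) and (7.4) give $|\mathcal F|\le5^{(1/2+o(1))\sqrt n}$.

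*The lower bound.* This is the construction of Saxton and Thomason [21]. Let $q$ be the largest prime with $N=q^2+q+1\le n/4$, so that $q=(1/2+o(1))\sqrt n$. By Singer's theorem [22], $\mathbb Z/N\mathbb Z$ has a subset of size $q+1$ in which every nonzero difference occurs exactly once. From each of these $q+1$ residue classes, choose at most one of its four representatives in $[4N]$. All $5^{q+1}$ choices give Sidon subsets of $[n]$.

*The typical size.* Fix $\varepsilon>0$. Let $\mathcal F$ be either the family of Sidon sets of size at least $(2/5+\varepsilon)\sqrt n$, or the family of those of size at most $(2/5-\varepsilon)\sqrt n$. Suppose that $|\mathcal F|\ge5^{(1/2-o(1))\sqrt n}$ along a subsequence.

Then (7.3) and (7.4) force $\sum_{|P|\ne4}\sqrt{|P|}=o(\sqrt n)$, so the part of $M$ in these components is negligible. Let there be $N_4$ components of size $4$, of which $M$ meets $\alpha N_4$ in expectation. We have $N_4\le(1/2+o(1))\sqrt n$ and
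$$
N_4\big(h(\alpha)+\alpha\log4\big)\ge\big(\tfrac12\log5-o(1)\big)\sqrt n.
$$
The function $h(\alpha)+\alpha\log4$ has maximum $\log5$, attained only at $\alpha=4/5$. So $N_4=(1/2+o(1))\sqrt n$ and $\alpha\to4/5$. Thus $\mathbb E|S|=(2/5+o(1))\sqrt n$, contrary to the choice of $\mathcal F$. ∎
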